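\documentclass{llncs}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\KS}{C}
\DeclareMathOperator{\CAM}{CAM}
\DeclareMathOperator{\CBP}{CBP}
\DeclareMathOperator{\rnKt}{rnKt}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\prob}{Prob}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\NW}{NW}
\DeclareMathOperator{\tab}{tab}

\newcommand{\E}{\mathbb{E}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Muchnik's Conditional Complexity Theorem\\ in Polynomial Time with Logarithmic Precision\\ via Optimal Reconstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Optimal reconstruction}
\institute{}
\maketitle

\begin{abstract}
Time-bounded analogues of theorems on Kolmogorov complexity are often proven with a generator that admits reconstruction: a test that recognizes the outputs produced from a string yields a short and efficient description of this string. Known generators of this kind have either a superlogarithmic seed or a superlogarithmic excess in the description. We construct a hitting set generator that has neither. For inputs of length $n$ and outputs of length $m$, the seed has $O(\log n)$ bits, the description has $m+O(\log n)$ bits, and the reconstruction takes probabilistic polynomial time. Moreover, the description belongs to a polynomial list that does not depend on the test.

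As a result, Muchnik's conditional complexity theorem holds with logarithmic precision for a deterministic polynomial-time encoder and a polynomial-time Arthur--Merlin decoder. This precision was known for polynomial space, while for polynomial time the best bound was $O(\log^3 n)$. We also obtain language compression, a coding theorem and symmetry of information for Arthur--Merlin complexity with logarithmic error. Finally, we show that Merlin can be removed from Muchnik's theorem if and only if randomized time-bounded conditional complexity can be approximated in probabilistic polynomial time.
\end{abstract}

\section{Introduction}
Muchnik's theorem~\cite{muchnik} says that a string $a$ of length $n$ has a fingerprint of length $\KS(a|b)$ which is simple given $a$ alone and which allows one to restore $a$ given $b$. Both statements hold with precision $O(\log n)$. The proof relies on exhaustive search, so one asks how much of the theorem survives when computations are bounded. Musatov, Romashchenko and Shen~\cite{mrs} proved two versions with precision $O(\log^3 n)$: one for polynomial space, and one for polynomial time where the decoder is an Arthur--Merlin protocol. Musatov~\cite{musatov} restored the logarithmic precision for polynomial space by searching through the seeds of the Nisan--Wigderson generator. That search is not available in polynomial time.

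The term $\log^3 n$ is not specific to Muchnik's theorem. It appears in the language compression theorem of Buhrman, Lee and van Melkebeek~\cite{blm}, in symmetry of information~\cite{lee-rom}, and in recent work on meta-complexity~\cite{ghllo}. It is the seed length of the version of Trevisan's extractor~\cite{trevisan,rrv} that extracts all the entropy. What these applications need is efficient \emph{reconstruction}: from a test that recognizes the $m$-bit outputs produced from $x$, one has to get a description of $x$ of length about $m$. The other known tools meet only part of this requirement. The dispersers of Ta-Shma, Umans and Zuckerman~\cite{tuz} have logarithmic seed and logarithmic entropy loss, but come without efficient reconstruction. Reconstructive generators with logarithmic seed~\cite{trevisan,umans} give descriptions of length polynomial in $m$. The direct product generator~\cite{hirahara-nd} gives $m+O(\log n)$ bits, but these bits depend on a seed of length $nm$.

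We construct a generator that has logarithmic seed, descriptions of length $m+O(\log n)$ and polynomial-time reconstruction at once (Theorem~\ref{generator}). Both logarithmic terms are optimal up to a constant factor. The key idea is to leave the long seed of Trevisan's function out of the description. We describe a prefix of $x$ by Trevisan's function, and compute the seed from the description of the rest of $x$. If every seed obtained in this way is bad, then this failure is itself a test. It compresses the rest of $x$ so strongly that a good seed can be written down at no cost.

With this generator we prove Muchnik's theorem in polynomial time with logarithmic precision (Theorem~\ref{main}) and remove the term $\log^3 n$ from the other results mentioned above. The decoder in Theorem~\ref{main} is an Arthur--Merlin protocol, as in~\cite{mrs}. An ordinary probabilistic decoder would break every pseudo-random generator used in cryptography, and Theorem~\ref{equivalence} determines exactly when such a decoder exists. Our generator is one-sided: it needs a test that recognizes \emph{all} the outputs. So we do not obtain an explicit optimal extractor, and the applications turn out not to need one.

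Several ingredients come from earlier work. Cutting a source and using its suffix to produce a seed for its prefix is due to Nisan and Ta-Shma~\cite{nisan-tashma}, and the cut is guessed in the dispersers of~\cite{tashma,tuz}. Shortening a source by passing to its Nisan--Wigderson advice is the idea of~\cite{tuz}. Letting a seed carry information resembles bits-back coding~\cite{bitsback}. The simulation of queries by an Arthur--Merlin protocol follows Feigenbaum and Fortnow~\cite{ff}, as it does in~\cite{blm}. The new part is the treatment of bad seeds and the recursion built on it.

Sect.~\ref{pre} contains definitions and the two results we use without proof. In Sect.~\ref{muchnik} we construct the generator and prove Muchnik's theorem. The other consequences are collected in Sect.~\ref{consequences}.

\section{Preliminaries}\label{pre}
\subsection{Kolmogorov complexity}
Fix universal machines that simulate all others with polynomial slowdown. The time-bounded complexity $\KS^t(x|y)$ is the least length of a program that prints $x$ on input $y$ within $t$ steps. We use two of its variants, with the notation of~\cite{blm}.
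\begin{itemize}
\item $\CBP^t(x|y)$ is the least length of a probabilistic program that prints $x$ on input $y$ within $t$ steps with probability at least $2/3$.
\item $\CAM^t(x|y)$ is the least length of a nondeterministic program that gets $y$ and a random string, runs for at most $t$ steps, and has the following property. For at least $2/3$ of the random strings there is an accepting path, and all accepting paths print $x$.
\end{itemize}
In the second case we say that Arthur tosses the coins and Merlin chooses the path. These measures are also denoted by $\mathrm{rK}^t$ and $\mathrm{rnK}^t$. A superscript $A$ indicates access to an oracle $A$. Logarithms are binary, and $u\circ v$ is the concatenation of $u$ and $v$.

\subsection{Codes and designs}
We need a binary code that can be list-decoded close to agreement $1/2$.
\begin{theorem}[\cite{stv}]\label{code}
For every $n$ and $0<\eps<1/2$ there is a code $x\mapsto\hat x$ from $\bits^n$ to $\bits^{2^r}$, where $r=O(\log(n/\eps))$, with encoding in time $\poly(n/\eps)$ and the following property. Given a word of length $2^r$, one can list in time $\poly(n/\eps)$ all $x$ such that $\hat x$ agrees with this word in at least a fraction $1/2+\eps$ of the positions.
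\end{theorem}
The positions of a codeword are indexed by strings $w\in\bits^r$.

A family of $r$-element sets $S_1,\dots,S_\ell\subset\{1,\dots,d\}$ is a \emph{weak $\rho$-design} if $\sum_{j<i}2^{|S_i\cap S_j|}\le\rho(\ell-1)$ for every $i$.
\begin{theorem}[\cite{rrv}]\label{design}
For all $r$ and $\ell$ there is a weak $1$-design with $d=O(r^2\log(\ell+1))$. For every $\rho>1$ there is a weak $\rho$-design with $d=r\lceil r/\ln\rho\rceil$. Both can be found in time $\poly(\ell,d)$.
\end{theorem}

\subsection{Trevisan's function}
Fix a code and a weak $\rho$-design. Trevisan's function~\cite{nw,trevisan} maps a string $x\in\bits^n$ and a seed $s\in\bits^d$ to the $\ell$-bit string
$$R(x,s)=\hat x(s|_{S_1})\,\hat x(s|_{S_2})\cdots\hat x(s|_{S_\ell}).$$
Fix an index $i$. For $w\in\bits^r$ let $s[w]$ be the seed $s$ with its bits in $S_i$ replaced by $w$. The $i$th bit of $R(x,s[w])$ is $\hat x(w)$. For $j<i$, the $j$th bit depends on only $|S_i\cap S_j|$ bits of $w$. Write down the truth tables of these $i-1$ functions of $w$, and pad the result with zeros to $\rho\ell$ bits. We call this string the \emph{table} $\tab(x,s,i)$. It is computable in polynomial time. Knowing $s$, $i$ and the table, one can find the first $i-1$ bits of $R(x,s[w])$ for every $w$.

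\subsection{Tests and decoders}
A \emph{test} is a function $T\colon\bits^m\to[0,1]$, and $\E T$ is its average value. A \emph{query} to $T$ at a point $z$ returns a bit that equals $1$ with probability $T(z)$, independently of all other queries. We say that $T$ \emph{catches} a list of strings with advantage $\gamma$ if $T(z)\ge\E T+\gamma$ for every $z$ in the list. For instance, if a list lies in a set of density at most $1/2$, then the indicator of this set catches it with advantage $1/2$.

A \emph{decoder} is a probabilistic algorithm that gets $n$, $m$, a \emph{fingerprint} $p$ and a \emph{hint} $h$, and has access to a test. It works in \emph{stages}, each taking time $\poly(n)$. A stage starts with a string called the state, tosses coins, asks all its queries at once, and computes a new state from the answers. The number of queries is determined by the state.

We say that the decoder \emph{recovers} $x$ if there are states $\xi_0,\xi_1,\dots,\xi_e$ such that $\xi_0$ is the input, $\xi_e$ is final and has output $x$, and the $j$th stage turns $\xi_{j-1}$ into $\xi_j$ with probability at least $9/10$. If the $j$th stage asks $Q_j$ queries, the \emph{cost} of the recovery is
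$$|h|+\sum_{j=1}^e\log(Q_j+2).$$
The cost bounds the number of stages. Repeating each stage and taking the most frequent result, we get an ordinary probabilistic algorithm that prints $x$ with high probability. The terms $\log(Q_j+2)$ will pay for the simulation by an Arthur--Merlin protocol.

\section{Muchnik's theorem}\label{muchnik}
\subsection{Subject overview}
Without resource bounds the theorem reads as follows.
\begin{theorem}[\cite{muchnik}]
If $|a|=n$ and $\KS(a|b)<k$, then some string $p$ of length at most $k$ satisfies $\KS(a|p,b)=O(\log n)$ and $\KS(p|a)=O(\log n)$.
\end{theorem}
The version of Musatov~\cite{musatov} assumes that $a$ is obtained from $b$ in space $s$. Both $p$ and $a$ are then computed in space $O(s)+\poly(n)$, with precision $O(\log n+\log\log s)$. The explicit on-line matchings of Teutsch~\cite{teutsch} allow one to compute $p$ in polynomial time, but the decoder still has to run through exponentially many strings. The Arthur--Merlin version in~\cite{mrs} makes both directions run in polynomial time. There the fingerprint is a table of Trevisan's function for a weak $1$-design. This table depends on a seed of $O(\log^3 n)$ bits, and the seed has to be chosen with $b$ in hand. It is this choice that we need to avoid.

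\subsection{Proof overview}
Everything follows from the next theorem. The list $G_m(x)$ is the output of the generator, and $F_m(x)$ is the list of possible fingerprints.

\begin{theorem}\label{generator}
There are a decoder and a polynomial-time algorithm that, given $x\in\bits^n$ and $1\le m\le n$, computes two nonempty lists $G_m(x)$ and $F_m(x)$ of $m$-bit strings, with the following property. If a test $T$ catches $G_m(x)$ with advantage $1/2$, then for some $p\in F_m(x)$ and some hint the decoder with access to $T$ recovers $x$ at cost $O(\log n)$.
\end{theorem}

Let $D=D(n)=\poly(n)$ be a bound on the length of both lists. An element of $G_m(x)$ is specified by a seed of $O(\log n)$ bits, and the lower bound for dispersers~\cite{rt} shows that this order is necessary in general. The description length is also optimal. Indeed, the lists of any $2^{m-1}/D$ strings are caught by one test, so some of these strings need $m-O(\log n)$ bits.

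The proof is an induction that reduces $n$ to $\sqrt n$ at cost $O(\log n)$. If $m\le n^{1/4}$, we replace $x$ by its table for a design with short seed and large $\rho$. The table is shorter than $\sqrt n$, and the induction hypothesis applies to it. This is done in Sect.~\ref{sect-short}.

For larger $m$, an output consists of a short output $v$ for $x$, followed by Trevisan's function of a prefix of $x$ with the seed taken from $v$. As the prefix grows, we stop just before the test ceases to recognize the second part. At this point the prefix can be recovered from its table and a good seed. After one more bit, the test must be recognizing $v$, so all of $x$ can be recovered from a short fingerprint $q$. The table and $q$ occupy exactly $m$ bits, which leaves no room for the seed. So we generate polynomially many seeds from $q$. If one of them is good, we are done. Otherwise ``being a bad seed'' is a test that catches all of them, and anyone who knows the prefix can query it. Then $q$ has a much shorter description, and a good seed fits in the space saved. This seed must still be computable from $x$, and to ensure this we may have to move to a shorter prefix. The details are in Sect.~\ref{sect-long}.

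In Sect.~\ref{sect-am} we simulate the decoder by an Arthur--Merlin protocol, and in Sect.~\ref{sect-proof} we derive Muchnik's theorem.

\subsection{Recovering a string from its table}\label{sect-table}
The two lemmas of this section are the standard analysis of Trevisan's function. We state them so that the quality of a seed is itself a test.

Let $\ell\le n$ and $1/(2n^2)\le\delta\le1/2$. Let $R$ be Trevisan's function with $\ell$ output bits, built from any weak design and from the code with $\eps=\delta/(2n)$. Let $T$ be a test on pairs $(s,z)\in\bits^d\times\bits^\ell$.

The following \emph{listing procedure} gets a seed $s$, an index $i$ and a table. For every $w\in\bits^r$ it computes from the table the first $i-1$ bits of $R(x,s[w])$, call them $z_w$. It picks a random bit $\beta$ and a random $u\in\bits^{\ell-i}$, and queries $T$ at $(s[w],\,z_w\circ\beta\circ u)$. Its guess for $\hat x(w)$ is $\beta$ if the answer is $1$, and $1-\beta$ otherwise. Finally, it list-decodes the word formed by the guesses. All $2^r=\poly(n)$ queries are asked at once.

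For given $x$ and $i$, let $Z(s)$ be the probability that the list obtained from $s$, $i$ and $\tab(x,s,i)$ contains $x$. Call the seed $s$ \emph{good} if $Z(s)\ge\delta/(2n)$.

\begin{lemma}\label{hybrid}
If $\E_s\,T(s,R(x,s))\ge\E T+\delta$, then $\E Z\ge\delta/n$ for some $i$. In particular, for this $i$ there is a good seed.
\end{lemma}
\begin{proof}
Let $H_i$ be the average of $T(s,z)$, where $s$ is uniform, the first $i$ bits of $z$ are those of $R(x,s)$, and the remaining bits are uniform. Since $H_\ell-H_0\ge\delta$, there is an $i$ with $H_i-H_{i-1}\ge\delta/n$.

Let $P_\beta$ be the average of $T(s[w],\,z_w\circ\beta\circ u)$ over $u$, and put $\beta^*=\hat x(w)$. The guess at position $w$ is correct with probability
$$\tfrac12P_{\beta^*}+\tfrac12(1-P_{1-\beta^*})=\tfrac12+\left(P_{\beta^*}-\tfrac12(P_0+P_1)\right).$$
For uniform $s$ and $w$ the seed $s[w]$ is uniform, so the expression in parentheses has average $H_i-H_{i-1}$. Hence the expected fraction of correct guesses is at least $1/2+\delta/n$. This fraction never exceeds $1$, so it reaches $1/2+\delta/(2n)$ with probability at least $\delta/n$. In that event the list contains $x$.\qed
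\end{proof}

\begin{lemma}\label{select}
If $s$ is good, then $x$ can be recovered from $s$ and $\tab(x,s,i)$ in one stage at cost $O(\log n)$.
\end{lemma}
\begin{proof}
Run the listing procedure $\lceil6n/\delta\rceil$ times in parallel, and let $L$ be the union of the lists. It has at most $M=\poly(n)$ elements and misses $x$ with probability at most $e^{-3}<1/20$.

View $n$-bit strings as polynomials of degree less than $n$ over a field of characteristic $2$ and size between $20Mn$ and $40Mn$. Choose an element $\alpha$ of the field at random. The probability that some $y\in L$ other than $x$ satisfies $y(\alpha)=x(\alpha)$ is at most $1/20$. Fix $\alpha$ for which this bound holds over the choice of $L$ alone. The hint consists of $i$, $\alpha$ and $x(\alpha)$, and the stage outputs the element of $L$ that has this value at $\alpha$.\qed
\end{proof}

Note that whoever knows $x$ and $i$ can answer a query to $Z$. It suffices to compute the table, run the listing procedure once, and check whether $x$ is in the list. So a query to $Z$ amounts to $\poly(n)$ simultaneous queries to $T$.

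\subsection{Short outputs}\label{sect-short}
We now start the proof of Theorem~\ref{generator}. Put
$$n'=\lfloor\sqrt n\rfloor,\qquad\lambda=\lfloor n^{1/4}\rfloor,\qquad\rho=\lceil n^{1/8}\rceil,\qquad\gamma(n)=\frac12-\frac1{\log n}.$$
We use two instances of Trevisan's function on $n$-bit strings, each for all output lengths $\ell\le n$. In both of them $r=O(\log n)$.
\begin{itemize}
\item The function $\TR_\ell$ has $\delta=1/n$ and a weak $1$-design. Its tables have $\ell$ bits. Adding unused bits, we assume that its seeds have the same length $d=O(\log^3 n)$ for all $\ell$.
\item The function $\NW_\ell$ has $\delta=1/(2n^2)$ and a weak $\rho$-design. Its tables have $\rho\ell$ bits. Its seeds have $O(\log n)$ bits, because $\ln\rho=\Omega(\log n)$.
\end{itemize}
Seeds of $\TR$ are denoted by $s$, and seeds of $\NW$ by $\sigma$. Choose a constant $n_0$ such that for all $n\ge n_0$
\begin{equation}\label{room}
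n'\ge16,\qquad\rho\lambda\le n',\qquad d+\rho d\le\lambda.
\end{equation}
For such $n$ we have $\log n'\le\frac12\log n$, and hence
\begin{equation}\label{gap}
\gamma(n)-\frac1n\ge\gamma(n')\ge\frac14.
\end{equation}

We prove the theorem by induction on $n$, with the advantage $1/2$ replaced by the smaller number $\gamma(n)$. Denote the resulting bound on the cost by $K(n)$. If $n<n_0$, both lists consist of the string $0^m$, and the hint is $x$ itself. From now on $n\ge n_0$.

Let $m\le\lambda$. By~\eqref{room}, the tables of $\NW_m$ can be padded with zeros to length $n'$, and $m\le n'$. So their lists are already defined. Put
\begin{align*}
G_m(x)&=\{\NW_m(x,\sigma)\}_\sigma\ \cup\ \bigcup_{\sigma,i}G_m(\tab(x,\sigma,i)),\\
F_m(x)&=\bigcup_{\sigma,i}F_m(\tab(x,\sigma,i)).
\end{align*}

\begin{lemma}\label{short}
Let $m\le\lambda$. If $T$ catches $G_m(x)$ with advantage $\gamma(n')$, then $x$ can be recovered from some $p\in F_m(x)$ at cost $K(n')+O(\log n)$.
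\end{lemma}
\begin{proof}
Regard $T$ as a test on pairs that ignores the seed. It catches all strings $\NW_m(x,\sigma)$ with advantage at least $1/4$. So Lemma~\ref{hybrid} gives an index $i$ and a good seed $\sigma$. The same test catches $G_m(\tab(x,\sigma,i))$ with advantage $\gamma(n')$. By the induction hypothesis, this table is recovered at cost $K(n')$ from an element of its list of fingerprints. We add $\sigma$ to the hint and recover $x$ by Lemma~\ref{select}.\qed
\end{proof}

\subsection{Long outputs}\label{sect-long}
Now let $m>\lambda$ and $\ell=m-\lambda$. For $0\le c\le n$ let $x_c$ be the string $x$ with all bits after the first $c$ replaced by zeros. For $v\in\bits^\lambda$ let $\bar v$ be the first $d$ bits of $v$. The generator is
$$G_m(x)=\{\,v\circ\TR_\ell(x_c,\bar v)\ :\ 1\le c\le n,\ v\in G_\lambda(x)\,\}.$$

The list $F_m(x)$ contains strings of two types. Each begins with a table of $\TR_\ell$, which has $\ell$ bits. Here $c$ ranges over $0,\dots,n$, all indices and short seeds range over all their values, and strings from $F_\lambda(x)$ are padded to $n$ bits when they serve as arguments of $\NW_d$.
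\begin{description}
\item[Type A:] $\tab(x_c,s,i)\circ q$, where $q\in F_\lambda(x)$ and $s=\NW_d(q,\sigma)$.
\item[Type B:] $\tab(x_c,s,i)\circ s\circ\tab(y,\sigma',i')$, where $s=\NW_d(x,\sigma)$, the string $y$ is either $x$ or an element of $F_\lambda(x)$, and the last table is a table of $\NW_d$.
\end{description}
A string of type A has $m$ bits. A string of type B has $\ell+d+\rho d$ bits, which is at most $m$ by~\eqref{room}, and we pad it with zeros. Neither list depends on a test.

\begin{lemma}\label{long}
Let $m>\lambda$. If $T$ catches $G_m(x)$ with advantage $\gamma(n)$, then $x$ can be recovered from some $p\in F_m(x)$ at cost $K(n')+O(\log n)$.
\end{lemma}
\begin{proof}
For $1\le c\le n$ define a test on $\bits^\lambda$ by
$$T_c(v)=T\bigl(v\circ\TR_\ell(x_c,\bar v)\bigr).$$
Call $c$ \emph{easy} if $\E T_c\ge\E T+1/n$. By convention $0$ is easy as well. Let $c^*$ be the largest number such that $0,1,\dots,c^*$ are all easy.

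Let $T^\circ(s,z)$ be the average of $T(s\circ u\circ z)$ over $u\in\bits^{\lambda-d}$. A query to $T^\circ$ is one query to $T$. We have $\E T^\circ=\E T$ and $\E_s\,T^\circ(s,\TR_\ell(x_c,s))=\E T_c$. Thus for every easy $c\ge1$ we may apply Lemma~\ref{hybrid} to $x_c$, $\TR_\ell$ and $T^\circ$. It gives an index $i_c$ and a test $Z_c$ on $\bits^d$ with $\E Z_c\ge1/n^2$. A seed $s$ is \emph{good for $c$} if $Z_c(s)\ge1/(2n^2)$. Since $x_0$ is known in advance, we declare every seed good for $0$ and put $i_0=1$. Two facts hold for every easy $c$.

\smallskip
\emph{Fact 1. If $s$ is good for $c$, then $x_c$ is recovered from $s$ and $\tab(x_c,s,i_c)$ at cost $O(\log n)$. If $c<n$, one more bit of the hint gives $x_{c+1}$.}

This is Lemma~\ref{select}.

\smallskip
\emph{Fact 2. Let $y\in\bits^n$, and suppose that none of the seeds $\NW_d(y,\sigma)$ is good for $c$. Then $y$ is recovered from $x_c$ and some table $\tab(y,\sigma',i')$ of $\NW_d$ at cost $O(\log n)$.}

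Indeed, in this case $c\ge1$. The test $1-Z_c$ has average at most $1-1/n^2$, and it exceeds $1-1/(2n^2)$ on all strings $\NW_d(y,\sigma)$. So Lemmas~\ref{hybrid} and~\ref{select} apply to $y$, $\NW_d$ and this test. We put $\sigma'$ and $i_c$ into the hint. Knowing $x_c$ and $i_c$, the decoder replaces each query to $1-Z_c$ by $\poly(n)$ simultaneous queries to $T$. The result is still one stage with $\poly(n)$ queries.

\smallskip
Say that $c$ is \emph{served} if at least one of the seeds $\NW_d(x,\sigma)$ is good for $c$. The number $0$ is served. There are three cases.

\smallskip
\emph{Case 1. Some $c\le c^*$ is not served.} Take the least such $c$. Then $c\ge1$, and some $s=\NW_d(x,\sigma)$ is good for $c-1$. Use the fingerprint of type B that consists of $\tab(x_{c-1},s,i_{c-1})$, the seed $s$, and the table that Fact~2 provides for $c$ and $y=x$. The decoder finds $x_{c-1}$ and $x_c$ by Fact~1, and then finds $x$ by Fact~2.

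\smallskip
\emph{Case 2. All $c\le c^*$ are served, and $c^*=n$.} Some $s=\NW_d(x,\sigma)$ is good for $n$. Use any fingerprint of type B that begins with $\tab(x_n,s,i_n)\circ s$. Fact~1 gives $x_n=x$.

\smallskip
\emph{Case 3. All $c\le c^*$ are served, and $c^*<n$.} Write $c=c^*$. The number $c+1$ is not easy. Hence, by the definition of $G_m(x)$ and by~\eqref{gap}, every $v\in G_\lambda(x)$ satisfies
$$T_{c+1}(v)\ \ge\ \E T+\gamma(n)\ >\ \E T_{c+1}-\frac1n+\gamma(n)\ \ge\ \E T_{c+1}+\gamma(n').$$
By Lemma~\ref{short}, there is $q\in F_\lambda(x)$ from which $x$ is recovered with the test $T_{c+1}$ at cost $K(n')+O(\log n)$. Once $x_{c+1}$ is known, each query to $T_{c+1}$ is exactly one query to $T$, so the cost does not change. It remains to recover $q$ and $x_{c+1}$ at cost $O(\log n)$.

Suppose that some $s=\NW_d(q,\sigma)$ is good for $c$. Use the fingerprint $\tab(x_c,s,i_c)\circ q$ of type A, and put $\sigma$ into the hint. The decoder reads $q$, computes $s$, and finds $x_{c+1}$ by Fact~1.

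Otherwise Fact~2 applies to $y=q$. Since $c$ is served, some $s=\NW_d(x,\sigma)$ is good for $c$. Use the fingerprint of type B that consists of $\tab(x_c,s,i_c)$, the seed $s$, and the table that Fact~2 provides for $q$. The decoder finds $x_c$ and $x_{c+1}$ by Fact~1, and then finds $q$ by Fact~2.

\smallskip
In all cases the hint also says which of these procedures to follow.\qed
\end{proof}

\begin{proof}[of Theorem~\ref{generator}]
Lemmas~\ref{short} and~\ref{long} complete the induction step, with $K(n)=K(n')+O(\log n)$. The logarithms of the successive lengths decrease geometrically, so $K(n)=O(\log n)$.

Let $\tau(n)$ be the time needed to compute the lists. The lists for short outputs require $\poly(n)$ recursive calls on strings of length $n'$. The lists for long outputs require $\poly(n)$ additional steps per element of $G_\lambda(x)$ and $F_\lambda(x)$. So $\tau(n)\le n^C\tau(n')$ for a constant $C$, and $\tau(n)=O(n^{2C})$.

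Finally, a query made at an inner level of the recursion is translated into one query to $T$ by at most $O(\log\log n)$ polynomial-time maps. Thus every stage of the decoder runs in time $\poly(n)$.\qed
\end{proof}

\subsection{Arthur--Merlin simulation}\label{sect-am}
The tests in our applications are given by nondeterministic machines. Merlin can prove that the answer to a query is $1$, but not that it is $0$. Following~\cite{ff}, we tell Arthur how many answers $1$ to expect.

\begin{lemma}\label{am}
Let $T(z)$ be the probability over a random string $\omega$ that a given nondeterministic machine accepts $(z,\omega)$ in time $t$. Suppose that the decoder with access to $T$ recovers $x$ from $p$ at cost $O(\log n)$. Then an Arthur--Merlin protocol that gets this machine, $p$ and $O(\log n)$ bits of advice prints $x$ in time $\poly(n,t)$. The machine may have an additional input or an oracle.
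\end{lemma}
\begin{proof}
Let $\xi_0,\dots,\xi_e$ be the states from the definition of recovery. Let $\mu_j\le Q_j$ be the expected number of answers $1$ when the $j$th stage starts from $\xi_{j-1}$. The advice consists of $n$, $m$, the hint and the integers $\nu_j=\lfloor100\mu_j\rfloor$. In self-delimiting form $\nu_j$ takes $O(\log(Q_j+2))$ bits, so the advice has $O(\log n)$ bits in total.

Arthur chooses at once the coins for $N$ independent runs of every stage, including the strings $\omega$ for all queries. The stages are then processed in order. In stage $j$, the current state and the coins determine the queries of all $N$ runs. Merlin must give accepting computations for at least $N(\nu_j-1)/100$ of these queries, or else the protocol rejects. The remaining queries are answered by $0$. The most frequent result of the $N$ runs becomes the new state.

Consider the runs of stage $j$ that start from the correct state $\xi_{j-1}$ and use the true answers. Take $N$ to be a sufficiently large polynomial in $n$. By Chebyshev's inequality, with probability at least $2/3$ the following holds for all $j$ simultaneously:
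\begin{itemize}
\item the total number of answers $1$ differs from $N\mu_j$ by at most $0.01N$;
\item at least $0.8N$ runs produce $\xi_j$.
\end{itemize}
Fix such coins. If Merlin proves all answers $1$, he meets the quota in every stage. Conversely, suppose that the state before stage $j$ is $\xi_{j-1}$ and that Merlin meets the quota. The number of answers $1$ that he withholds is at most
$$N(\mu_j+0.01)-N(\nu_j-1)/100\le0.03N.$$
So at least $0.77N$ runs still produce $\xi_j$, and the new state is correct. By induction on $j$, every accepting path prints $x$.\qed
\end{proof}

\subsection{Proof of the theorem}\label{sect-proof}
We first prove a statement that covers all our applications to Arthur--Merlin complexity. In it the machines for $W$ and $f$ are fixed and may use an oracle, which is then also given to the protocol. The constants may depend on these machines.

\begin{lemma}\label{preimages}
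Suppose that, given $b$, a nonempty set $W\subset\bits^N$ is recognized nondeterministically in time $t\ge N+n$, and a function $f\colon W\to\bits^n$ is computed in time $t$. If a string $a$ has at least $2^{-k}|W|$ preimages, then there is a string $p$ of length at most $k$ such that
$$\KS^{\poly(n)}(p|a)=O(\log n),\qquad\CAM^{\poly(t)}(a|p,b)=O(\log n+\log N).$$
\end{lemma}
\begin{proof}
Put $m=k+\lceil\log D\rceil+7$. If $m\ge n$, let $p$ be the first $\min\{k,n\}$ bits of $a$, and include the other $O(\log n)$ bits in the program. So assume that $m<n$.

We use the hashing test of Goldwasser and Sipser~\cite{gs}. Put
$$j=\max\{0,\lfloor\log|f^{-1}(a)|\rfloor-3\},$$
and let $g\colon\bits^N\to\bits^j$ be a random affine map over the field of two elements. Define
$$T(z)=\prob_g\{\exists w\in W\colon\ g(w)=0\ \text{and}\ z\in G_m(f(w))\}.$$
If $j>0$, the expected number of zeros of $g$ in $f^{-1}(a)$ is at least $8$. The values of $g$ are pairwise independent, so there is a zero with probability at least $7/8$. If $j=0$, every point is a zero. Thus $T(z)\ge7/8$ for all $z\in G_m(a)$. On the other hand, $2^j\ge|f^{-1}(a)|/16$, and therefore
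$$\E T\le|W|\,2^{-j}D\,2^{-m}\le16\cdot2^kD\,2^{-m}\le1/8.$$

So $T$ catches $G_m(a)$ with advantage $3/4$. By Theorem~\ref{generator} and Lemma~\ref{am}, the string $a$ is printed by an Arthur--Merlin protocol that gets $b$, $N$, $j$, some element of $F_m(a)$ and $O(\log n)$ bits of advice. Let $p$ be the first $k$ bits of this element, and add its other bits to the advice. Given $a$, the string $p$ is computed in polynomial time from $k$ and a position in the list $F_m(a)$.\qed
\end{proof}

\begin{theorem}\label{main}
Let $a$ be a string of length $n$, let $b$ be a string, and let $t\ge n+|b|$ and $k$ be numbers such that $\KS^t(a|b)<k$. Then there is a string $p$ such that
\begin{itemize}
\item[\textbullet] $\CAM^{\poly(t)}(a|p,b)=O(\log n+\log\log t)$;
\item[\textbullet] $|p|\le k$;
\item[\textbullet] $\KS^{\poly(n)}(p|a)=O(\log n)$.
\end{itemize}
The constants and the polynomials depend only on the universal machines.
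\end{theorem}
\begin{proof}
If $k\ge n$, take $p=a$. Otherwise round $t$ up to a power of two, so that it can be specified by $O(\log\log t)$ bits. Let $W$ be the set of programs of length less than $k$ that print an $n$-bit string on input $b$ within $t$ steps. We encode these programs by strings of length $N=k$. Let $f$ map a program to its output. Then $|W|\le2^k$, and $a$ has a preimage. Apply Lemma~\ref{preimages}, with $n$, $k$ and $t$ added to the condition $b$. Moving these three numbers into the program costs $O(\log n+\log\log t)$ bits.\qed
\end{proof}

If $t$ is polynomial in $n$, then all time bounds are polynomial and the precision is $O(\log n)$, as in Muchnik's original theorem.

\section{Other consequences}\label{consequences}
\subsection{Compression, coding and symmetry of information}
The first and the third statements below were proven with error $O(\log^3 n)$ in~\cite{blm} and~\cite{lee-rom} respectively.

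\begin{corollary}\label{three}
\begin{enumerate}
\item For every $A\subset\bits^n$ and every $x\in A$,
$$\CAM^{\poly(n),A}(x)\le\log|A|+O(\log n).$$
\item Let a polynomial-time algorithm sample a distribution $\mathcal D$ on pairs of $n$-bit strings, given $1^n$. For every pair $(x,y)$ in its support,
\begin{align*}
\CAM^{\poly(n)}(x)&\le\log(1/\mathcal D(x))+O(\log n),\\
\CAM^{\poly(n)}(y|x)&\le\log(1/\mathcal D(y|x))+O(\log n),
\end{align*}
where $\mathcal D(x)$ and $\mathcal D(y|x)$ are the marginal and the conditional probabilities.
\item For all $n$-bit strings $x$ and $y$ and all $t\ge n$,
$$\CAM^{\poly(t)}(x)+\CAM^{\poly(t)}(y|x)\le\KS^t(x,y)+O(\log n+\log\log t).$$
\end{enumerate}
\end{corollary}
\begin{proof}
In each case we apply Lemma~\ref{preimages} and include $p$ in the program.

For the first statement, let $W=A$ and let $f$ be the identity.

For the second, let $W$ be the set of all random strings of the sampler, and let $f$ give the first component of the sampled pair. Then apply the lemma again with condition $x$, to the set $W_x=f^{-1}(x)$ and to the function that gives the second component.

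For the third, we may assume that $k=\KS^t(x,y)+1$ is at most $2n$, since the left side is at most $2n+O(1)$. Round $t$ up to a power of two. Let $W$ be the set of programs shorter than $k$ that print a pair of $n$-bit strings within $t$ steps. Define $f$ and $W_x$ as above. The two applications of the lemma give fingerprints of lengths at most $\lceil\log(|W|/|W_x|)\rceil$ and $\lceil\log|W_x|\rceil$. Their sum is at most $k+2$.\qed
\end{proof}

Goldberg, Hu, Lu, Lyu and Oliveira~\cite{ghllo} consider the measure $\rnKt$, which is the minimum over $t$ of $\CAM^t+\lceil\log t\rceil$. They prove that it satisfies symmetry of information on average with error $O(\log^3 n)$. The error can now be made logarithmic.

\begin{corollary}
Let $\mathcal D$ be as in Corollary~\ref{three} and let $L\ge1$. With probability at least $1-1/L$ over a pair $(x,y)$ drawn from $\mathcal D$,
$$\rnKt(x)+\rnKt(y|x)\le\rnKt(x,y)+\log L+O(\log n).$$
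\end{corollary}
\begin{proof}
By Corollary~\ref{three}, the left side is at most $\log(1/\mathcal D(x,y))+O(\log n)$. The measure $\rnKt$ is $O(n)$ on all pairs, and at most $2^j\poly(n)$ pairs have measure $j$. So for a large enough constant $C$, the pairs with $\mathcal D(x,y)<2^{-\rnKt(x,y)}/(Ln^C)$ have total probability at most $1/L$.\qed
\end{proof}

\subsection{Decoding without Merlin}
Theorem~\ref{generator} applies to every test, not only to nondeterministic ones. This allows us to say exactly when Muchnik's theorem holds with an ordinary probabilistic decoder. Hirahara~\cite{hirahara-soi} showed how an algorithm that approximates time-bounded complexity can serve as a test in proofs of symmetry of information, and we use it in the same way. Below, $t$ ranges over integers with $t\ge|a|+|b|+2$.

\begin{theorem}\label{equivalence}
The following statements are equivalent.
\begin{enumerate}
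\item There are a polynomial $q$ and a constant $c$ such that whenever $\CBP^t(a|b)\le k$, some string $p$ of length at most $k$ satisfies
$$\CBP^{q(t)}(a|p,b)\le c\log t\quad\text{and}\quad\KS^{q(t)}(p|a)\le c\log t.$$
\item There are a polynomial $q$, a constant $c$ and a probabilistic polynomial-time algorithm with input $(a,b,k,1^t)$ that accepts with probability at least $2/3$ if $\CBP^t(a|b)\le k$, and rejects with probability at least $2/3$ if $\CBP^{q(t)}(a|b)>k+c\log t$.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume the first statement. Run all deterministic programs of length at most $c\log t$ on $a$ for $q(t)$ steps, and keep the outputs $p$ of length at most $k$. For each such $p$ and each probabilistic program of length at most $c\log t$, estimate the probability that the program prints $a$ on input $(p,b)$ within $q(t)$ steps. There are polynomially many estimates, so with probability at least $2/3$ we can make all of them accurate to within $0.05$. Accept if some estimate is at least $0.61$.

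Suppose that the estimates are accurate. If $\CBP^t(a|b)\le k$, we accept. Conversely, if we accept, then some program prints $a$ from $(p,b)$ with probability at least $0.56$. Taking the most frequent output of constantly many runs, we get $\CBP^{\poly(t)}(a|b)\le k+O(\log t)$. This proves the second statement, with a larger polynomial and a larger constant.

Now assume the second statement, and reduce the error of the algorithm to $1/8$. Let $n=|a|$ and $\CBP^t(a|b)\le k$. There are $t_1=\poly(t)\ge t$ and an integer $k_1=k+O(\log t)$, with $k_1\ge k$, such that $\CBP^{t_1}(z|b)\le k_1$ for all $m\le n$ and all $z\in G_m(a)$. Put $m=k_1+\lceil c\log t_1\rceil+4$. If $m\ge n$, let $p$ be the first $\min\{k,n\}$ bits of $a$, and include the others in the program.

Otherwise let $T(z)$ be the probability that the algorithm accepts $(z,b,k_1,1^{t_1})$. Then $T(z)\ge7/8$ for all $z\in G_m(a)$. Fewer than $2^{m-3}$ strings $z$ satisfy $\CBP^{q(t_1)}(z|b)\le k_1+c\log t_1$, and $T(z)\le1/8$ for all the others. Hence $\E T\le1/4$, and Theorem~\ref{generator} applies. The decoder answers its own queries by running the algorithm. So $a$ is computed in probabilistic time $\poly(t)$ from $b$, an element of $F_m(a)$ and $O(\log t)$ further bits. As before, we let $p$ be the first $k$ bits of this element.\qed
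\end{proof}

The second statement holds if $\mathrm{NP}\subseteq\mathrm{BPP}$, since its promise problem has a Merlin--Arthur protocol. It fails if one-way functions exist, since the algorithm would distinguish the output of a pseudo-random generator~\cite{hill} from a random string. Thus Theorem~\ref{main} holds unconditionally, whereas removing Merlin from it is exactly as hard as approximating randomized time-bounded conditional complexity.

\end{document}
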